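\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\co}{\colon\thinspace}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Outer automorphisms of linear groups]{Outer automorphism groups
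  of finitely presented linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that the outer automorphism groups of finitely presented
  linear groups are exactly the countable recursively presented
  groups.  In fact, for each $n \geq 2$ there is a single finitely
  presented subgroup of some $\GL_d(\CC)$ whose subgroups of type
  $\F_n$ realize all of them.  This settles the finitely presented form
  of a question of Bumagin and Wise on residually finite groups.  The
  result fails for $n = \infty$: if $G \leq \GL_d(\CC)$ has type
  $\F_\infty$, then for each prime $p$ the elementary abelian
  $p$--subgroups of $\Out(G)$ have bounded rank.  Our examples are
  amalgamated products, and their automorphisms are computed from the
  action on the Bass--Serre tree.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

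\section*{Introduction}

A countable group is \textit{recursively presented} if it has a
presentation
\begin{equation*}
  \la x_0,x_1,x_2,\ldots \ | \ r_0,r_1,r_2,\ldots \ra
\end{equation*}
whose relators can be listed by an algorithm.  If $G$ is finitely
presented then $\Out(G)$ is recursively presented, but it need not be
finitely generated.  The best known example is the Baumslag--Solitar
group $BS(2,4)$, treated by Collins and Levin \cite{CL}.  Clay explained
this example by means of a deformation space of $G$--trees, and
suggested that such spaces might determine the finiteness properties of
other outer automorphism groups \cite{Clay}.  Andrew, Hughes and
Valiunas recently decided when $\Out(G)$ is finitely generated for a
commensurating HNN extension of a free abelian group \cite{AHV}.  On the
positive side, $\Out(G)$ is arithmetic if $G$ is virtually polycyclic
\cite{BG} and finitely generated if $G$ is compact special \cite{Fio}.
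These last two classes consist of finitely presented linear groups, and
we ask what can be said about $\Out(G)$ for such groups in general.
Throughout, \textit{linear} means linear over $\CC$.

Much is known if $G$ is only required to be finitely generated.  Bumagin
and Wise proved that every countable group is the outer automorphism
group of a finitely generated group, and that every finitely presented
group is the outer automorphism group of a finitely generated residually
finite group \cite{BW}.  They asked whether residual finiteness can
always be achieved.  Minasyan realized every countable group with $G$
finitely generated and simple \cite{Min}.  With $G$ finitely generated
and residually finite, Logan realized the finitely generated residually
finite groups \cite{Log19} and, up to a direct factor of order two, the
finitely generated recursively presented groups \cite{Log15}.  He also
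studied the strong form of the question, in which $G$ is to be finitely
presented and residually finite, and pointed out how little was known
about it \cite{LogBJ}.  The groups of Bumagin and Wise do not help here.
They are kernels in the Rips construction \cite{Rips}, and such kernels
are in general not finitely presented.

Our first aim is to answer the strong form of the question, and to do so
with linear groups, which are residually finite by Mal'cev's theorem.
We prove that \textit{for every $n \geq 2$, a group is isomorphic to
$\Out(G)$ for some linear group $G$ of type $\F_n$ if and only if it is
countable and recursively presented} (Theorem \ref{th:main}).  Type
$\F_2$ is finite presentability.  For fixed $n$ all of the groups $G$
lie in one finitely presented subgroup of one $\GL_d(\CC)$.  Thus the
outer automorphism group of a finitely presented linear group can be
$\Q$, or Thompson's simple group $V$, or a group with unsolvable word
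problem.

Our second aim is to show that this is as far as one can go.  \textit{If
$G$ is linear and of type $\F_\infty$, then for each prime $p$ the
elementary abelian $p$--subgroups of $\Out(G)$ have bounded rank}
(Theorem \ref{th:bound}).  So $V$ occurs for every finite $n$ and does
not occur for $n = \infty$.

The examples come from what we call a rigid cover of a group $P$.
Roughly, this is a linear group $\Gamma$ mapping onto $P$, in which
every automorphism of a subgroup containing the kernel is a conjugation.
Rigid covers with finitely generated kernel are obtained in Section
\ref{sc:covers} by a variant of the argument of Bumagin and Wise.  The
new step, in Section \ref{sc:amalgam}, raises the finiteness type of the
kernel by one.  From covers $\Gamma_1,\Gamma_2$ of $P$ and a cover $B$
of their fibre product we form
\begin{equation*}
  \Gamma = (\Gamma_1 \times B) *_B (\Gamma_2 \times B),
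\end{equation*}
where the edge group is embedded as the graph of $B \to \Gamma_i$.  The
kernel of $\Gamma \to P$ is again an amalgam.  At the first step its
vertex groups are not finitely presented, but the missing relations on
each side follow from the relations of $B$ on the other side.  The group
$\Gamma$ is a semidirect product $(\Gamma_1 * \Gamma_2) \rtimes B$, and
in this form it is a relative of Miller's residually finite groups with
unsolvable conjugacy problem \cite{Mil}.  The idea of combining the Rips
construction with fibre products is due to Baumslag, Bridson, Miller and
Short \cite{BBMS}.

Rigid covers alone realize every group of type $\F_{n+1}$ (Corollary
\ref{co:typeF}).  To reach all recursively presented groups we also use
the higher dimensional Higman embedding theorem, which was proved this
year \cite{BM,OAI} and is quoted as Theorem \ref{th:higman}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

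\section{Rigid covers}\label{sc:covers}

\subsection{Definitions}\label{ssc:def}

A group has \textit{type $\F_k$} if it has a classifying space with
finite $k$--skeleton, and \textit{type $\F_\infty$} if it has type
$\F_k$ for all $k$.  For $k \geq 2$, a group has type $\F_k$ if and only
if it is finitely presented and of type $\FP_k$ \cite{Brown}.  Type
$\F_k$ is preserved by extensions, and an amalgam has type $\F_k$ if its
vertex and edge groups do.  We use Bass--Serre theory as in \cite{Serre}
and write $c_g$ for the conjugation $h \mapsto ghg^{-1}$.

For a group $\Gamma$, let $\pi(\Gamma)$ be the set of primes that occur
as orders of elements, and let $\Omega(\Gamma)$ be the subgroup
generated by the elements of prime order.  A finitely generated linear
group is virtually torsion-free by Selberg's lemma, so for such a group
$\pi(\Gamma)$ is finite.

Our induction needs a little more than linearity.

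\begin{definition}\label{def:trace}
  A group $\Gamma$ is \textit{trace-separated} if it has finitely many
  representations $\sigma_j\co \Gamma \to \GL_{d_j}(\CC)$ such that for
  every $g \neq 1$ there is a $j$ with $\tr \sigma_j(g) \neq d_j$.
\end{definition}

The direct sum of the $\sigma_j$ is faithful, so a trace-separated group
is linear.  Subgroups of the orthogonal group $O(d)$ are
trace-separated, and so are finite direct products of trace-separated
groups.

\begin{definition}\label{def:cover}
  Let $k \geq 1$.  A \textit{rigid $k$--cover} of a group $P$ is an
  epimorphism $\rho\co \Gamma \to P$, with kernel $K$, such that:
  \begin{itemize}
  \item[(C1)] $\Gamma$ is trace-separated and of type $\F_\infty$;
  \item[(C2)] $K$ has type $\F_k$;
  \item[(C3)] $\Omega(\Gamma)$ is a nontrivial subgroup of $K$ and has
    trivial centralizer in $\Gamma$;
  \item[(C4)] if $K \leq G \leq \Gamma$, then every automorphism of $G$
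    is the restriction of $c_\gamma$ for some $\gamma \in \Gamma$.
  \end{itemize}
\end{definition}

\begin{lemma}\label{lm:out}
  Let $\rho\co \Gamma \to P$ be a rigid $k$--cover, let $L \leq P$ and
  put $G = \rho^{-1}(L)$.  Then $\Out(G) \cong N_P(L)/L$.
\end{lemma}

\begin{proof}
  The map $N_\Gamma(G) \to \Aut(G)$ is injective by (C3) and surjective
  by (C4).  Hence $\Out(G) \cong N_\Gamma(G)/G \cong N_P(L)/L$.
\end{proof}

\subsection{A small cancellation group}\label{ssc:sc}

We now construct rigid $1$--covers.  The idea of adding torsion relators
to the Rips construction in order to control automorphisms comes from
\cite{BW}.  We give a full proof, since we need to prescribe the torsion
and to treat all subgroups that contain the kernel.

Let $P$ have a finite presentation with generators $x_1,\ldots,x_m$ and
nonempty reduced relators.  Take new letters $a,b$.  Let
$y_1,\ldots,y_\ell$ be a list of the relators of $P$ and the words
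$x_j^{\pm 1}ax_j^{\mp 1}$, $x_j^{\pm 1}bx_j^{\mp 1}$.  For an integer
$M \geq 2$ put
\begin{equation*}
  R_i = y_i\, ab^{iM+1}ab^{iM+2}\cdots ab^{iM+M}, \qquad w = a^2bab^2.
\end{equation*}
For distinct odd primes $p,q,r,s$ define
\begin{equation}\label{eq:H}
  H = \la a,b,x_1,\ldots,x_m \ | \ a^p,\ b^q,\ (ab)^r,\ w^s,\
  R_1,\ldots,R_\ell \ra.
\end{equation}
The subgroup $N = \la a,b \ra$ is normal and $H/N \cong P$.

Let $\mathcal{R}$ be the set of cyclic permutations of the relators and
their inverses.  A \textit{piece} is a common prefix of two distinct
elements of $\mathcal{R}$.  Set $\lambda = 1/100$.

\begin{lemma}\label{lm:sc}
  If $M$ is large enough, then for all large enough $p,q,r,s$ the
  presentation \eqref{eq:H} satisfies $C'(\lambda)$, every relator has
  length greater than $150$, and no $R_i$ is a proper power.
\end{lemma}

\begin{proof}
  For $1 \leq j < M$, the word $ab^{iM+j}a$ occurs exactly once among
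  the relators and their inverses, read cyclically.  So $R_i$ is not a
  proper power, and no piece contains one of these words.  A piece in
  $R_i$ therefore has length at most $3(i+1)M + |y_i| + 2$, while $|R_i|
  \geq iM^2$.  This fixes the choice of $M$.  A piece in one of the
  other four relators either occurs in some $R_i^{\pm 1}$, read
  cyclically, or is a common prefix of powers of two distinct words of
  length at most $6$ that are not proper powers.  Its length is bounded
  independently of the primes.
\end{proof}

Fix such a choice.  We use Greendlinger's lemma and the torsion theorem
\cite[Theorems V.4.4 and V.10.1]{LS}, which here say the following.
\begin{itemize}
\item[(G)] A nonempty reduced word that is trivial in $H$ has a subword
  $V$ that is a prefix of some $R \in \mathcal{R}$ with $|V| >
  (1-3\lambda)|R|$.
\item[(T)] An element of finite order in $H$ is conjugate to a power of
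  $a$, $b$, $ab$ or $w$.
\end{itemize}
By (G), the elements $a,b,ab,w$ have orders exactly $p,q,r,s$, and $a$
does not commute with $b$.

\begin{lemma}\label{lm:periodic}
  Let $W$ be a cyclically reduced word.  Suppose that a subword $V$ of a
  positive power of $W$ is a prefix of $R \in \mathcal{R}$, with $|V| >
  (1-3\lambda)|R|$ and $|W| < 4\lambda|R|$.  Then $W$ is a cyclic
  permutation of a power of $a$, $b$, $ab$ or $w$.
\end{lemma}

\begin{proof}
  After cyclically permuting $W$ we can write $V = WV'$ and $R = WR'$.
  By periodicity $V'$ is a prefix of $V$, so it is a prefix of both $R$
  and $R'W$.  It is too long to be a piece, so $R'W = WR'$.  Thus $W$
  and $R$ are powers of a common word.  As $|W| < |R|$, the relator $R$
  is a proper power, and the claim follows from Lemma \ref{lm:sc}.
\end{proof}

\begin{lemma}\label{lm:product}
  Let $g \in H$ and suppose that $a^i \neq 1$, $b^j \neq 1$ and
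  $a^igb^jg^{-1}$ has finite order.  Then $g \in \la a \ra \la b \ra$,
  and $(a^i,b^j)$ is $(a,b)$ or $(a^{-1},b^{-1})$.
\end{lemma}

\begin{proof}
  We may assume that $|i| < p/2$ and $|j| < q/2$.  Let $U$ be a shortest
  word representing an element of $\la a \ra g \la b \ra$.  It does not
  begin with $a^{\pm 1}$ or end with $b^{\pm 1}$.  So $W =
  a^iUb^jU^{-1}$ is cyclically reduced, and it has finite order in $H$.
  Apply (G) to a trivial positive power of $W$ to obtain $V$ and $R$.
  This power of $W$ is made of \textit{power blocks} $a^i,b^j$ and, if
  $U$ is nonempty, \textit{$U$--blocks} $U^{\pm 1}$.  As $U$ is
  geodesic, the part of $V$ in any $U$--block has length at most
  $|R|/2$.

  If $R$ were $a^{\pm p}$ or $b^{\pm q}$, then $V$ would lie in a single
  block and have length at most $|R|/2$.  So $R$ is some other relator.
  The part of $V$ in a power block is then a piece, and has length less
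  than $\lambda|R|$.  Suppose that $V$ meets two consecutive
  $U$--blocks.  The shorter of the two parts is the inverse of a subword
  of the other, so it occurs in both $R$ and $R^{-1}$.  No nontrivial
  element of a free group is conjugate to its inverse, so this shorter
  part is also a piece.

  We claim that $|W| < 4\lambda|R|$.  If $U$ is empty, then $V$ is long
  enough to contain a whole power block of each kind, and the claim
  follows.  Let $U$ be nonempty.  If $V$ meets at most three
  $U$--blocks, then it meets at most four power blocks, and all but one
  of its parts in $U$--blocks are pieces.  (When there are three, the
  middle part is the longest.)  This gives $|V| \leq (1/2 +
  6\lambda)|R|$, a contradiction.  So $V$ contains two whole consecutive
  $U$--blocks and a whole power block of each kind.  Hence $U$, $a^i$
  and $b^j$ all have length less than $\lambda|R|$, which proves the
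  claim.

  By Lemma \ref{lm:periodic}, all letters of $W$ have exponents of the
  same sign.  So $U$ is empty, and $a^ib^j$ is a cyclic permutation of a
  power of $a$, $b$, $ab$ or $w$.  This forces $i = j = \pm 1$.
\end{proof}

\subsection{Covers with finitely generated kernel}\label{ssc:base}

\begin{proposition}\label{prop:base}
  Let $P$ be finitely presented and let $\Sigma$ be a finite set of
  primes.  Then $P$ has a rigid $1$--cover $H \to P$ with $\pi(H) \cap
  \Sigma = \emptyset$.
\end{proposition}

\begin{proof}
  Take $H$ as in \eqref{eq:H} with $p,q,r,s \notin \Sigma$.  Condition
  (C2) is clear.  By (T) we have $\pi(H) = \{p,q,r,s\}$ and $\Omega(H) =
  N$.  Suppose that $z$ centralizes $N$.  Then $azbz^{-1} = ab$ has
  finite order, so $z = a^ib^j$ by Lemma \ref{lm:product}.  It follows
  that $a^i$ commutes with $b$ and $b^j$ commutes with $a$.  Since $a$
  and $b$ have prime order and do not commute, $z = 1$.  This proves
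  (C3).

  Let $N \leq G \leq H$ and let $\alpha\co G \to H$ be injective.  By
  (T), after composing with a conjugation we have $\alpha(a) = a^i$ and
  $\alpha(b) = gb^jg^{-1}$.  The element $\alpha(ab)$ has finite order.
  By Lemma \ref{lm:product}, after a further conjugation by a power of
  $a$, the map $\alpha$ either fixes both $a$ and $b$ or inverts both.
  In the second case $\alpha(w)^{-1} = b^2aba^2$ has finite order.  This
  contradicts (G) and Lemma \ref{lm:periodic}, because $b^2aba^2$ is not
  a cyclic permutation of $w$ or of $(ab)^3$.  So $\alpha$ is the
  identity on $N$.  Then $h^{-1}\alpha(h)$ centralizes the normal
  subgroup $N$ for each $h \in G$, so $\alpha$ is the inclusion.  This
  proves (C4).

  The group $H$ is hyperbolic, hence of type $\F_\infty$.  It acts
  properly and cocompactly on a CAT(0) cube complex \cite{Wise}, so it
  is virtually special \cite{Agol}.  Thus a finite index subgroup embeds
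  in a finitely generated right-angled Coxeter group \cite{HW}.  Such a
  Coxeter group embeds in an orthogonal group, by the following
  observation of Agol \cite{Agol2}.  For $t \in \R$, consider the
  symmetric form in which the basis vectors have square $1$, and two of
  them pair to $0$ or $-t$ according as the corresponding generators
  commute or not.  Reflections in the basis vectors define a
  representation whose entries are integer polynomials in $t$.  For $t =
  1$ it is the Tits representation, which is faithful, so it is faithful
  for every transcendental $t$.  For small $t$ the form is positive
  definite.  Inducing up to $H$, we embed $H$ in an orthogonal group.
  This proves (C1).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{An amalgam over a fibre product}\label{sc:amalgam}

In this section we build a rigid $(k+1)$--cover out of three rigid
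$k$--covers.  Fix $k \geq 1$, a group $P$ of type $\F_{k+2}$, and rigid
$k$--covers $\rho_i\co \Gamma_i \to P$ with kernels $K_i$, for $i =
1,2$.  Their fibre product is
\begin{equation*}
  \Lambda = \{ (\gamma_1,\gamma_2) \in \Gamma_1 \times \Gamma_2 \ | \
  \rho_1(\gamma_1) = \rho_2(\gamma_2) \}.
\end{equation*}

\subsection{Finiteness of the fibre product}\label{ssc:fibre}

We use the criterion of Bieri and Eckmann \cite{BE}, see also
\cite[Section VIII.4]{Brown}, in the following form.  Modules are left
modules, and a subscript denotes coinvariants.  If $S$ has type $\FP_k$
and $\Pi = \prod M_\iota$ is a direct product of free $\Z S$--modules,
then
\begin{equation}\label{eq:BE}
  \Pi_S = \prod (M_\iota)_S \quad \text{and} \quad H_j(S;\Pi) = 0
  \text{ for } 0 < j < k.
\end{equation}
Conversely, a finitely generated group $S$ has type $\FP_k$ if
$H_j(S;\Pi) = 0$ for $0 < j < k$ whenever $\Pi$ is a direct product of
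copies of $\Z S$.

Suppose that $S$ has type $\FP_k$ and is normal in a group $A$, and that
$\Pi$ is a product of free $\Z A$--modules.  Then $\Pi_S$ is a product
of free $\Z[A/S]$--modules.  By \eqref{eq:BE}, the
Lyndon--Hochschild--Serre spectral sequence gives $H_j(A;\Pi) \cong
H_j(A/S;\Pi_S)$ for $j < k$, and an exact sequence
\begin{equation}\label{eq:five}
  H_{k+1}(A/S;\Pi_S) \to H_k(S;\Pi)_{A} \to H_k(A;\Pi) \to
  H_k(A/S;\Pi_S) \to 0.
\end{equation}

The next lemma is a case of what is known as the $n$-$(n+1)$-$(n+2)$
conjecture \cite{Kuc}.  The proof is short because both kernels are
finitely generated.

\begin{lemma}\label{lm:fibre}
  The group $\Lambda$ has type $\F_{k+1}$.
\end{lemma}

\begin{proof}
  The fibre product of two epimorphisms from finitely presented groups
  onto a group of type $\F_3$ is finitely presented if one of the
  kernels is finitely generated.  This is the asymmetric 1-2-3 theorem
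  \cite{BHMS}.  So $\Lambda$ is finitely presented.  It has type $\F_k$
  because $\Lambda/K_1 \cong \Gamma_2$.  It remains to show that
  $H_k(\Lambda;\Pi) = 0$ for $\Pi = \prod_I \Z\Lambda$.  Apply
  \eqref{eq:five} to $K_1 \leq \Lambda$.  As $\Gamma_2$ has type
  $\F_\infty$, it is enough to show that $H_k(K_1;\Pi)_\Lambda = 0$.

  Put $\Pi' = \prod_I \Z\Gamma_1$ and apply \eqref{eq:five} to $K_1 \leq
  \Gamma_1$.  As $P$ has type $\F_{k+2}$ and $\Gamma_1$ has type
  $\F_\infty$, we get $H_k(K_1;\Pi')_{\Gamma_1} = 0$.  So it suffices to
  show that the $\Lambda$--equivariant map
  \begin{equation}\label{eq:coinv}
    H_k(K_1;\Pi)_{K_2} \to H_k(K_1;\Pi')
  \end{equation}
  induced by the projection $\Lambda \to \Gamma_1$ is an isomorphism.

  Let $F_*$ be a resolution of $\Z$ by free right $\Z K_1$--modules that
  are finitely generated in degrees at most $k$.  For a family $M =
  (M_\iota)_{\iota \in I}$ of $\Z K_1$--modules, let $D_*(M)$ be the
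  cokernel of the injective chain map
  \begin{equation*}
    F_* \otimes_{K_1} \prod M_\iota \to \prod (F_* \otimes_{K_1}
    M_\iota).
  \end{equation*}
  Each $D_j$ is a right exact functor of $M$, and $D_j = 0$ for $j \leq
  k$.  Hence $H_{k+1}(D_*(M))$ is a right exact functor of $M$.  When
  all $M_\iota$ are free, the long exact sequence identifies it
  naturally with $H_k(K_1;\prod M_\iota)$.

  Let $z_1,\ldots,z_m$ generate $K_2$.  They commute with $K_1$, so left
  multiplication by the elements $z_j - 1$ gives an exact sequence of
  free $\Z K_1$--modules
  \begin{equation*}
    (\Z\Lambda)^m \to \Z\Lambda \to \Z\Gamma_1 \to 0.
  \end{equation*}
  By right exactness, $H_k(K_1;\Pi')$ is the quotient of $H_k(K_1;\Pi)$
  by the images of the $z_j - 1$.  Thus \eqref{eq:coinv} is an
  isomorphism.
\end{proof}

\subsection{The group $\Gamma$ and its tree}\label{ssc:Gamma}

Now suppose that $(u_1,u_2)\co B \to \Lambda$ is a rigid $k$--cover with
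kernel $J$, and that $\pi(\Gamma_1)$, $\pi(\Gamma_2)$ and $\pi(B)$ are
pairwise disjoint.  The maps $u_i\co B \to \Gamma_i$ are onto and
$\rho_1u_1 = \rho_2u_2$.

\begin{definition}\label{def:Gamma}
  Let $V_i = \Gamma_i \times B$.  Define $\Gamma = V_1 *_E V_2$ by
  identifying $(u_1(b),b) \in V_1$ with $(u_2(b),b) \in V_2$ for all $b
  \in B$.  Define $\rho\co \Gamma \to P$ and $\theta\co \Gamma \to B$ by
  \begin{equation*}
    \rho(\gamma,b) = \rho_i(\gamma), \quad \theta(\gamma,b) = b \quad
    \text{for } (\gamma,b) \in V_i.
  \end{equation*}
  Put $K = \ker \rho$ and $C = K \cap E$.
\end{definition}

The map $\theta$ takes the edge group $E$ isomorphically onto $B$, and
takes $C$ onto the preimage of $K_1 \times K_2 \leq \Lambda$.  In
particular $\Gamma$ has type $\F_\infty$ and $C$ has type $\F_k$.  The
two copies of $1 \times J$ are identified in $\Gamma$, and form a normal
subgroup.

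Let $T$ be the Bass--Serre tree, and let $e = [v_1,v_2]$ be the edge
with stabilizer $E$, where $v_i$ has stabilizer $V_i$.  Since $\rho(E) =
P$, the group $K$ is transitive on the edges of $T$.  So for $L \leq P$
the group $G = \rho^{-1}(L)$ splits as
\begin{equation}\label{eq:G}
  G = (G_1 \times B) *_{G \cap E} (G_2 \times B), \quad \text{where }
  G_i = \rho_i^{-1}(L).
\end{equation}

\begin{lemma}\label{lm:tree}
  We have $\pi(\Gamma) = \pi(\Gamma_1) \cup \pi(\Gamma_2) \cup \pi(B)$
  and $\Omega(\Gamma) \leq K$.  Moreover:
  \begin{itemize}
  \item[1.] An element with order in $\pi(\Gamma_i)$ fixes exactly one
    vertex of $T$.  This vertex is in the orbit of $v_i$, and if it is
    $v_i$ then the element lies in $K_i \times 1$.
  \item[2.] The elements with order in $\pi(B)$ generate $1 \times
    \Omega(B)$, and the centralizer of this subgroup is $\ker \theta$.
  \item[3.] Both $\Omega(\Gamma)$ and $C$ have trivial centralizer in
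    $\Gamma$.
  \end{itemize}
\end{lemma}

\begin{proof}
  An element of prime order is conjugate into some $V_i$.  By (C3) and
  the disjointness of the sets of primes, an element of prime order in
  $V_i$ lies in $K_i \times 1$ or in $1 \times \Omega(B) \leq 1 \times
  J$.  Edge stabilizers are isomorphic to $B$, so they contain no
  element with order in $\pi(\Gamma_i)$.  This proves the first sentence
  and 1.  The subgroup $1 \times \Omega(B)$ is normal in $\Gamma$, and
  $g \in \Gamma$ acts on it as $\theta(g)$ does.  So 2 follows from (C3)
  for $B$.

  By 1, an element that centralizes $\Omega(\Gamma)$ fixes $v_1$.  It
  centralizes $\Omega(\Gamma_1) \times \Omega(B) \leq V_1$, so it is
  trivial.  The edges at $v_i$ are the translates $(\gamma,1)e$ with
  $\gamma \in \Gamma_i$.  The group $C$ fixes $(\gamma,1)e$ only if
  $\gamma$ centralizes $u_i\theta(C) = K_i$, that is, only if $\gamma =
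  1$.  Hence the fixed subtree of $C$ is $e$, and the centralizer of $C$
  lies in $E$.  By 2 it also lies in $\ker \theta$, so it is trivial.
\end{proof}

\subsection{Linearity}\label{ssc:linear}

We bend a representation along the edge group with a transcendental
parameter, in the manner of Shalen \cite{Sha}.

\begin{proposition}\label{prop:linear}
  The group $\Gamma$ is trace-separated.
\end{proposition}

\begin{proof}
  Define homomorphisms $x,y\co \Gamma \to \Gamma_1 \times \Gamma_2$ by
  $y = (u_1\theta,u_2\theta)$ and
  \begin{equation*}
    x(\gamma,b) = (\gamma,u_2(b)) \text{ on } V_1, \qquad
    x(\gamma,b) = (u_1(b),\gamma) \text{ on } V_2.
  \end{equation*}
  The map $(x,\theta)$ to the trace-separated group $\Gamma_1 \times
  \Gamma_2 \times B$ is injective on $V_1$ and on $V_2$.  This takes
  care of the elements of $\Gamma$ that fix a vertex of $T$.  We find
  one more representation for the hyperbolic elements.

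  Let $\sigma_1,\ldots,\sigma_m$ be representations of $\Gamma_1 \times
  \Gamma_2$ as in Definition \ref{def:trace}, of degrees
  $d_1,\ldots,d_m$.  Their matrix entries lie in a countable field.
  Choose $z_1,\ldots,z_m,t \in \CC$ algebraically independent over this
  field.  Let $\Gamma$ act on $\CC \oplus \bigoplus_j M_{d_j}(\CC)$ by
  \begin{equation*}
    \omega(g)\bigl(c,(X_j)_j\bigr) =
    \Bigl(c,\bigl(\sigma_j(x(g))\,X_j\,\sigma_j(y(g))^{-1}\bigr)_j\Bigr).
  \end{equation*}
  Consider the vector $v = (1,(I)_j)$ and the linear form
  \begin{equation*}
    \xi\bigl(c,(X_j)_j\bigr) = \sum_j z_j(\tr X_j - cd_j).
  \end{equation*}
  Then $\xi(v) = 0$.  For $g \in V_i$ we have $x(g) = y(g)$ if and only
  if $g \in E$.  So $\omega(E)$ preserves $v$ and $\xi$, while for $g
  \in V_i - E$
  \begin{equation}\label{eq:xi}
    \xi(\omega(g)v) = \sum_j z_j\bigl(\tr \sigma_j(x(g)y(g)^{-1}) -
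    d_j\bigr) \neq 0.
  \end{equation}

  The rank one operator $\nu = \xi(\,\cdot\,)v$ commutes with
  $\omega(E)$ and satisfies $\nu^2 = 0$.  Hence there is a
  representation $\sigma$ of $\Gamma$ that equals $\omega$ on $V_1$ and
  $(1+t\nu)\omega(1-t\nu)$ on $V_2$.  A hyperbolic element is conjugate
  to a product $g_1g_2\cdots g_{2\ell}$, with $\ell \geq 1$, whose
  factors lie alternately in $V_1 - E$ and $V_2 - E$.  Its trace under
  $\sigma$ is
  \begin{equation*}
    \tr\bigl(\omega(g_1)(1+t\nu)\omega(g_2)(1-t\nu)\cdots
    \omega(g_{2\ell})(1-t\nu)\bigr).
  \end{equation*}
  This is a polynomial in $t$, in which $t^{2\ell}$ has coefficient
  $(-1)^\ell\prod_j \xi(\omega(g_j)v)$.  By \eqref{eq:xi} the
  coefficient is nonzero.  So the trace is transcendental, and it
  differs from the degree of $\sigma$.
\end{proof}

\subsection{Finiteness of the kernel}\label{ssc:kernel}

By \eqref{eq:G} we have $K = A_1 *_C A_2$ with $A_i = K_i \times B$.
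All three groups have type $\F_k$, and so $K$ does.  The point of the
construction is that $K$ gains one more degree.

\begin{proposition}\label{prop:kernel}
  The group $K$ has type $\F_{k+1}$.
\end{proposition}

\begin{proof}
  We treat finite presentability separately.

  \medskip \noindent {\bf case 1}: $k = 1$.

  Let $F_i$ be a free group of finite rank with an epimorphism $f
  \mapsto \bar{f}$ onto $K_i$.  Choose $\eta_i\co F_i \to B$ so that
  $\eta_1(f)$ maps to $(\bar{f},1) \in \Lambda$ and $\eta_2(f)$ maps to
  $(1,\bar{f}) \in \Lambda$.  Then $\theta(C)$ is generated by $J$,
  $\eta_1(F_1)$ and $\eta_2(F_2)$.  Let $\widetilde{K}$ be the quotient
  of $(F_1 \times B) * (F_2 \times B)$ by the following relations, in
  which subscripts indicate the free factor:
  \begin{align*}
    (1,j)_1 &= (1,j)_2 && (j \in J), \\
    (f,\eta_1(f))_1 &= (1,\eta_1(f))_2 && (f \in F_1), \\
    (1,\eta_2(f))_1 &= (f,\eta_2(f))_2 && (f \in F_2).
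  \end{align*}
  Each line equates two homomorphisms defined on a finitely generated
  group, so $\widetilde{K}$ is finitely presented.  If $f \in F_1$ and
  $\bar{f} = 1$, then $\eta_1(f) \in J$, and the first two lines give
  $(f,1)_1 = 1$.  The same holds for $F_2$.  So $\widetilde{K}$ is the
  quotient of $A_1 * A_2$ that identifies the two copies of $C$.  That
  is, $\widetilde{K} \cong K$.

  \medskip \noindent {\bf case 2}: $k \geq 2$.

  Let $\Pi$ be a product of copies of $\Z K$.  We must show that
  $H_k(K;\Pi) = 0$.  By \eqref{eq:BE} we have $H_{k-1}(C;\Pi) = 0$.  So
  by the Mayer--Vietoris sequence it is enough to show that
  \begin{equation}\label{eq:MV}
    H_k(C;\Pi) \to H_k(A_1;\Pi) \oplus H_k(A_2;\Pi)
  \end{equation}
  is onto.  Let $C_1 \leq C$ be the kernel of $u_2\theta$.  In $A_2$ the
  group $C_1$ lies in $1 \times B$, which has type $\F_\infty$.  Hence
  $H_k(C_1;\Pi) \to H_k(A_2;\Pi)$ is zero.

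  In $A_1$ the group $C_1$ projects onto $K_1$, with kernel $1 \times
  J$.  Regarding $J$ and $B$ as subgroups of $A_1$, we get a commutative
  square
  \begin{equation*}
    \begin{array}{ccc}
      H_k(C_1;\Pi) & \longrightarrow & H_k(K_1;\Pi_J) \\
      \downarrow & & \downarrow \\
      H_k(A_1;\Pi) & \longrightarrow & H_k(K_1;\Pi_B).
    \end{array}
  \end{equation*}
  The top map is onto by \eqref{eq:five}, as $J$ has type $\F_k$.  The
  bottom map is an isomorphism, as $B$ has type $\F_\infty$.  The map
  $\Pi_J \to \Pi_B$ is a product of copies of the surjection $(\Z K)_J
  \to (\Z K)_B$.  The target of this surjection is a free $\Z
  K_1$--module, so it splits, and the right hand map is onto.  Therefore
  the left hand map is onto.

  Thus the image of \eqref{eq:MV} contains the first summand.  By
  symmetry it contains the second.
\end{proof}

\subsection{Automorphisms}\label{ssc:aut}

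\begin{proposition}\label{prop:rigid}
  If $K \leq G \leq \Gamma$, then every automorphism of $G$ is the
  restriction of an inner automorphism of $\Gamma$.
\end{proposition}

\begin{proof}
  Now let $A_i = G_i \times B$ denote the vertex groups in \eqref{eq:G}.
  Let $\alpha \in \Aut(G)$.  By Lemma \ref{lm:tree}(2), the subgroup $G
  \cap \ker \theta$ is characteristic in $G$.

  We first show that $\alpha(A_1)$ fixes a vertex.  Choose $h \in K_1
  \times 1$ of prime order.  By Lemma \ref{lm:tree}(1), and since $G$ is
  transitive on edges, there is a $g \in G$ such that $\beta =
  c_g\alpha$ sends $h$ to an element $(h',1) \in V_1$.  The only vertex
  fixed by this element is $v_1$.  Let $B'$ be the image under $\beta$
  of the subgroup $1 \times B$ of $A_1$.  It commutes with $(h',1)$, so
  $B' \leq V_1$.  Also $\theta(B') = B$, because $\beta$ induces an
  automorphism of $G/(G \cap \ker \theta) \cong B$.

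  Suppose that $B'$ fixes an edge at $v_1$.  The stabilizer of that edge
  in $\Gamma$ is a $V_1$--conjugate of $E$, and $\theta$ is injective on
  it, so it equals $B'$.  Then $B'$ projects onto $\Gamma_1$, and $h'$
  is central in $\Gamma_1$.  This contradicts (C3).  So the fixed
  subtree of $B'$ is $v_1$.  Since $\beta(A_1)$ normalizes $B'$, we
  conclude that $\beta(A_1) \leq A_1$.

  By the same argument $\beta^{-1}(A_1)$ fixes a vertex.  It contains
  $h$, so this vertex is $v_1$.  Hence $\beta(A_1) = A_1$.  Now $\beta$
  preserves $G_1 \times 1 = A_1 \cap \ker \theta$.  It also preserves
  the centralizer of this subgroup in $A_1$, which is $1 \times B$.  By
  (C4) for $\Gamma_1$ and for $B$, the restriction of $\beta$ to $A_1$
  is conjugation by an element of $V_1$.

  Thus $\alpha$ agrees on $A_1$ with $c_{\gamma_1}$ for some $\gamma_1
  \in \Gamma$.  Likewise it agrees on $A_2$ with some $c_{\gamma_2}$.
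  The element $\gamma_2^{-1}\gamma_1$ centralizes $C$, so it is trivial
  by Lemma \ref{lm:tree}(3).  As $A_1$ and $A_2$ generate $G$, we have
  $\alpha = c_{\gamma_1}$ on $G$.
\end{proof}

\begin{remark}\label{rm:deformation}
  The proof shows that the deformation space of the $G$--tree $T$ is
  invariant under $\Out(G)$.  Since $T$ is the tree of a one-edge
  amalgam, it is the only reduced tree in this space \cite{For}, and the
  retract constructed in \cite{Clay} is a point.  For $BS(2,4)$ the
  point stabilizers are finite and the complexity of the outer
  automorphism group comes from the retract.  Here all of it lies in one
  stabilizer.
\end{remark}

\begin{theorem}\label{th:covers}
  Let $k \geq 1$, let $P$ be a group of type $\F_{k+1}$ and let $\Sigma$
  be a finite set of primes.  Then $P$ has a rigid $k$--cover $\Gamma
  \to P$ with $\pi(\Gamma) \cap \Sigma = \emptyset$.
\end{theorem}

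\begin{proof}
  We use induction on $k$, for all $P$ and $\Sigma$ at once.  The case
  $k = 1$ is Proposition \ref{prop:base}.  Assume the theorem for $k$
  and let $P$ have type $\F_{k+2}$.  Choose rigid $k$--covers $\Gamma_1$
  and $\Gamma_2$ of $P$, one after the other, so that $\Sigma$,
  $\pi(\Gamma_1)$ and $\pi(\Gamma_2)$ are pairwise disjoint.  By Lemma
  \ref{lm:fibre} their fibre product has type $\F_{k+1}$.  So it has a
  rigid $k$--cover $B$ with $\pi(B)$ disjoint from these three sets.

  Form $\rho\co \Gamma \to P$ as in Definition \ref{def:Gamma}.  We have
  seen that $\Gamma$ has type $\F_\infty$.  Conditions (C1)--(C4) for $k
  + 1$ follow, in order, from Proposition \ref{prop:linear}, Proposition
  \ref{prop:kernel}, Lemma \ref{lm:tree} and Proposition
  \ref{prop:rigid}.  Lemma \ref{lm:tree} also gives $\pi(\Gamma) \cap
  \Sigma = \emptyset$.
\end{proof}

Taking $L$ trivial in Lemma \ref{lm:out}, we obtain a first realization
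result.

\begin{corollary}\label{co:typeF}
  For $n \geq 1$, every group of type $\F_{n+1}$ is the outer
  automorphism group of a linear group of type $\F_n$.
\end{corollary}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Realization of recursively presented groups}\label{sc:real}

\subsection{Normalizers of free subgroups}\label{ssc:normalizers}

In view of Lemma \ref{lm:out}, we want to write a given group as
$N_P(L)/L$, where both $P$ and $L$ have good finiteness properties.
Normalizer quotients play a similar role in the work of Logan
\cite{Log19}.  We need the following embedding theorem.

\begin{theorem}[{\cite[Theorem 1.1]{OAI}}]\label{th:higman}
  There is a group of type $\F_\infty$ into which every finitely
  presented group embeds.
\end{theorem}

For a fixed $n$ our argument needs only the version with $\F_{n+1}$ in
place of $\F_\infty$.  That version also follows from the work of
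Bartholdi and Mikhailov \cite{BM} and of Fournier-Facio and Zaremsky
\cite{FFZ}.

\begin{proposition}\label{prop:P}
  There is a group $P$ of type $\F_\infty$ such that every countable
  recursively presented group is isomorphic to $N_P(L)/L$ for some free
  subgroup $L \leq P$ of rank two.
\end{proposition}

\begin{proof}
  Let $U$ be as in Theorem \ref{th:higman} and fix a finite presentation
  of $U$.  A countable recursively presented group embeds in a finitely
  generated recursively presented group, with the images of the
  generators given by a computable sequence of words \cite{HNN}.  The
  latter group embeds in a finitely presented group \cite{Hig}, and so
  in $U$.  Effectively enumerate the recursively enumerable sets of
  words in the generators of $U$, and let $Q_0,Q_1,\ldots$ be the
  subgroups that they generate.  Then every countable recursively
  presented group is isomorphic to some $Q_j$.

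  The multiple HNN extension
  \begin{equation*}
    \la U,t_0,t_1,\ldots \ | \ t_jgt_j^{-1} = g \text{ for } g \in Q_j,\
    j \geq 0 \ra
  \end{equation*}
  is recursively presented, so it embeds in a group $P_0$ of type
  $\F_\infty$.  By Britton's lemma and by counting exponent sums,
  \begin{equation}\label{eq:britton}
    U \cap t_jUt_j^{-1} = Q_j, \qquad t_j \notin U, \qquad t_j^{-1}
    \notin Ut_jU.
  \end{equation}
  Define $P = P_0 *_U (U \times \la s \ra)$, with $\la s \ra$ infinite
  cyclic.  This group has type $\F_\infty$.  Fix $j$, write $t = t_j$
  and put $L = \la s,tst^{-1} \ra$.

  In the Bass--Serre tree of $P$, let $f = [v,v']$ be the edge with
  stabilizer $U$ whose vertices have stabilizers $P_0$ and $U \times \la
  s \ra$.  The edges $f$ and $tf$ are distinct and meet at $v$.  The
  edges $s^if$ at $v'$ are distinct, and so are the edges $ts^if$ at
  $tv'$.  Hence the natural map from the subdivided Bass--Serre tree of
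  $\Z * \Z$ onto $T_L = L(f \cup tf)$ is locally injective, and
  therefore injective.  It follows that $L$ is free of rank two, that
  $T_L$ is its minimal subtree, and that $L$ acts freely on the edges of
  $T_L$.  Moreover $f$ and $tf$ are the only edges of $T_L$ at $v$, and
  $T_L \cap Pv = Lv$.

  The normalizer $N_P(L)$ preserves $T_L$.  So each of its elements is
  the product of an element of $L$ and an element $g$ that fixes $v$ and
  permutes $\{f,tf\}$.  If $g$ interchanged the two edges, then $g \in
  tU$ and $gt \in U$, contrary to \eqref{eq:britton}.  So $g \in U \cap
  tUt^{-1} = Q_j$.  Conversely $Q_j$ commutes with $s$ and $t$, and
  hence with $L$.  Finally $L \cap Q_j$ fixes $f$, so it is trivial.
  Therefore $N_P(L) = L \times Q_j$.
\end{proof}

\subsection{The realization theorem}\label{ssc:main}

\begin{theorem}\label{th:main}
  Let $n \geq 2$.  There are an integer $d$ and a subgroup $\Gamma \leq
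  \GL_d(\CC)$ of type $\F_\infty$ such that the following are equivalent
  for every group $Q$:
  \begin{itemize}
  \item[1.] $Q$ is countable and recursively presented;
  \item[2.] $Q \cong \Out(G)$ for a subgroup $G \leq \Gamma$ of type
    $\F_n$;
  \item[3.] $Q \cong \Out(G)$ for a finitely presented linear group $G$;
  \item[4.] $Q \cong \Out(G)$ for a finitely presented residually finite
    group $G$.
  \end{itemize}
\end{theorem}

\begin{proof}
  Let $P$ be as in Proposition \ref{prop:P}.  By Theorem \ref{th:covers}
  it has a rigid $n$--cover $\rho\co \Gamma \to P$, and $\Gamma$ is
  linear and of type $\F_\infty$.  Given $Q$ as in 1, choose a free
  subgroup $L$ of rank two with $N_P(L)/L \cong Q$, and put $G =
  \rho^{-1}(L)$.  Both $\ker \rho$ and $L$ have type $\F_n$, so $G$
  does.  By Lemma \ref{lm:out} we have $\Out(G) \cong Q$.  Thus 1
  implies 2.  Clearly 2 implies 3, and 3 implies 4 by Mal'cev's theorem.

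  The remaining implication is standard and uses only a finite
  presentation of $G$.  The pairs of tuples of words that define
  mutually inverse endomorphisms of $G$ can be listed by an algorithm.
  Take one generator of $\Out(G)$ for each pair.  A word in these
  generators can be evaluated on the generators of $G$.  It is trivial
  in $\Out(G)$ exactly when, for some conjugating word, finitely many
  equalities hold in $G$.  So the trivial words can be listed as well,
  and 4 implies 1.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Linear groups of type $\F_\infty$}\label{sc:infinity}

We finish by showing that Theorem \ref{th:main} fails for $n = \infty$.
The following count is of a kind familiar from the study of free actions
of elementary abelian groups, see for instance \cite{Hel}.

\begin{lemma}\label{lm:count}
  Let $\Delta$ be a torsion-free group with a normal subgroup $\Delta_0$
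  such that $\Delta/\Delta_0 \cong (\Z/p)^r$, where $p$ is prime.
  Suppose that $\Delta_0$ has cohomological dimension $c < \infty$ and
  that $b = \dim H^*(\Delta_0;\FF_p)$ is finite.  Then $r \leq b(c+1)$.
\end{lemma}

\begin{proof}
  Assume that $r \geq 1$ and put $A = \Delta/\Delta_0$.  The dimension
  of $H^i(A;\FF_p)$ is $h_i = \binom{r+i-1}{i}$, which is nondecreasing
  in $i$.  A finite dimensional $\FF_pA$--module $M$ has trivial
  composition factors, so $\dim H^i(A;M) \leq h_i \dim M$.

  By Serre's theorem \cite[Theorem VIII.3.1]{Brown}, the group $\Delta$
  has cohomological dimension $c$.  So in the spectral sequence of the
  extension, the term $H^{c+1}(A;\FF_p)$ is killed by differentials
  coming from the terms $H^{c-j}(A;H^j(\Delta_0;\FF_p))$.  Hence
  $h_{c+1} \leq bh_c$.  As $h_{c+1}/h_c = (r+c)/(c+1)$, the lemma
  follows.
\end{proof}

We will apply this inside $\Aut(G)$, so we must pass from $G$ to
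$\Inn(G)$.

\begin{lemma}\label{lm:inn}
  Let $G$ be a linear group of type $\FP_\infty$ and let $\Delta_0$ be a
  torsion-free subgroup of finite index in $\Inn(G)$.  Then $\Delta_0$
  has finite cohomological dimension, and $H^*(\Delta_0;\FF_p)$ is
  finite dimensional for every prime $p$.
\end{lemma}

\begin{proof}
  A torsion-free linear group of type $\FP_\infty$ has finite
  cohomological dimension \cite{Kro}.  So $G$ has finite virtual
  cohomological dimension, and this bounds the Hirsch lengths of its
  finitely generated nilpotent subgroups.  Let $Z$ be the center of $G$.
  A finitely generated nilpotent subgroup of $G/Z$ is the image of one
  in $G$, so the same bound holds in $G/Z$.  The group $G/Z$ is linear,
  as it acts faithfully by conjugation on the linear span of $G$.  By
  the theorem of Alperin and Shalen \cite{AS}, a finitely generated
  linear group has finite virtual cohomological dimension if its
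  finitely generated unipotent subgroups have bounded Hirsch length.
  This proves the first claim.

  The group $Z$ has a finite index subgroup that is torsion-free of
  finite rank, so each $H_j(Z;\FF_p)$ is finite dimensional.  Let $G_0
  \leq G$ be the preimage of $\Delta_0$.  It has type $\FP_\infty$, so
  each $H_j(G_0;\FF_p)$ is finite dimensional.  The spectral sequence of
  the central extension $G_0 \to \Delta_0$ has $E^2_{i,j} =
  H_i(\Delta_0;\FF_p) \otimes H_j(Z;\FF_p)$.  Induction on $i$ now shows
  that each $H_i(\Delta_0;\FF_p)$ is finite dimensional.  Together with
  the first claim, this proves the second.
\end{proof}

\begin{theorem}\label{th:bound}
  Let $G$ be a linear group of type $\FP_\infty$ and let $p$ be a prime.
  Then the elementary abelian $p$--subgroups of $\Out(G)$ have bounded
  rank.
\end{theorem}

\begin{proof}
  For all but finitely many primes $\ell$, the group $G$ is virtually
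  residually a finite $\ell$--group \cite[Theorem 4.7]{Weh}.  For
  finitely generated groups this property passes to the automorphism
  group \cite{Lub}.  Using two such primes, we find a torsion-free
  subgroup $\Delta' \leq \Aut(G)$ of some finite index $m$.  Put
  $\Delta_0 = \Delta' \cap \Inn(G)$.  By Lemma \ref{lm:inn}, the numbers
  $b$ and $c$ of Lemma \ref{lm:count} are finite.

  Let $A \leq \Out(G)$ be an elementary abelian $p$--group.  Its
  intersection $A'$ with the image of $\Delta'$ has index at most $m$ in
  $A$.  The preimage $\Delta$ of $A'$ in $\Delta'$ is torsion-free, and
  $\Delta/\Delta_0 \cong A'$.  By Lemma \ref{lm:count}, the rank of $A$
  is at most $b(c+1) + \log_p m$.
\end{proof}

Thompson's group $V$ is finitely presented and contains every finite
group \cite{CFP}.  So Theorems \ref{th:main} and \ref{th:bound} give the
following.

\begin{corollary}\label{co:sharp}
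  Let $Q$ be $V$ or the direct sum of countably infinitely many groups
  of order two.  For every finite $n$, the group $Q$ is the outer
  automorphism group of a linear group of type $\F_n$.  It does not
  embed in the outer automorphism group of any linear group of type
  $\F_\infty$.
\end{corollary}

\begin{question}\label{qu:typeF}
  Let $G$ be a group with a finite classifying space, not necessarily
  linear.  Is there a bound on the ranks of the elementary abelian
  $p$--subgroups of $\Out(G)$?  Is there a bound on the ranks of its
  free abelian subgroups?
\end{question}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
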